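\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand\Sg{\Sigma_g}
\newcommand\Mg{{\mathcal M}_g}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Int{\operatorname{Int}}
\newcommand\id{\operatorname{Id}}
\newcommand\la{\lambda}
\newcommand\ph{\varphi}
\newcommand\ep{\epsilon}

\begin{document}

\title[Flatness of fiber sums]{Fiber sums of surface bundles over surfaces are flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $g\geq 2$, we prove that the fiber sum of \emph{any} two oriented
$\Sg$-bundles over closed oriented surfaces of positive genus carries a
smooth foliation transverse to the fibers. The same holds for every bundle
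whose monodromy along some non-separating simple closed curve is reducible
and of finite order. It follows that every surface bundle over a surface
becomes flat after an arbitrary ramified base change.
\end{abstract}

\maketitle

\section{Statement of the main results}\label{s:intro}

Fix a closed oriented surface $\Sg$ with $g\geq 2$, and write $\Mg$ for its
mapping class group. An oriented $\Sg$-bundle over $B$ is determined by its
monodromy $\rho:\pi_1B\to\Mg$, see~\cite{EE}. It is called \emph{flat} if it
has a smooth foliation complementary to the fibers, that is, if $\rho$ lifts
to the group $\Diff_+\Sg$ of $C^\infty$ diffeomorphisms. All our bases are
closed connected oriented surfaces.

Kotschick and Morita~\cite{KM} showed that any such bundle becomes flat after
fiber sum with a product $\Sigma_{h'}\times\Sg$, and pointed out that no
non-flat example is known. Whether one exists is asked again
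in~\cite{BCS,MT}, and the method of stabilization is developed further
in~\cite{Bowden}. In that method one lifts the generators of $\pi_1B$
arbitrarily and spends the new handles on writing the resulting error as a
product of commutators in the identity component $\Diff_0\Sg$. Since that
group is not uniformly perfect~\cite{BHW}, this gives no bound on $h'$.

Our first result says that neither the size nor the triviality of the second
summand matters.

\begin{theorem}\label{th:sum}
Any fiber sum of two oriented $\Sg$-bundles over surfaces of positive genus
is flat. Equivalently, a bundle is flat if its monodromy is trivial along an
essential separating simple closed curve.
\end{theorem}

Nothing is assumed about the summands. In particular they need not be known
to be flat, and there need not be any handle with trivial monodromy.

For a non-separating curve we can allow torsion. Recall that a mapping class
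is \emph{reducible} if it preserves the isotopy class of an essential
multicurve. A class of finite order is reducible unless its quotient orbifold
is a sphere with three cone points. The identity is reducible.

\begin{theorem}\label{th:per}
An oriented $\Sg$-bundle over a surface is flat if its monodromy along some
non-separating simple closed curve is reducible and of finite order.
\end{theorem}

By Gabai's theorem~\cite{Gabai}, a map between closed surfaces which is not
injective on fundamental groups kills an essential simple closed curve. Thus
the two theorems together give a statement about all bundles.

\begin{corollary}\label{cor:pull}
Let $E\to B$ be any oriented $\Sg$-bundle over a surface. Its pullback under
any map of surfaces $B'\to B$ which is not $\pi_1$-injective is flat. In
particular, its pullback under any branched covering with at least one branch
point is flat.
\end{corollary}

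For example, every Kodaira fibration pulls back to a smoothly flat Kodaira
fibration on a double cover of the base branched at two points. Taking for
$B'\to B$ a map that collapses one handle, we see that $h'=1$ always suffices
in the smooth stabilization of~\cite{KM}.

The proofs start from the fact that each generator occurs exactly twice in the
surface relator, while a homeomorphism can be prescribed on two geodesic
laminations at once. This allows us to choose topological lifts whose error
preserves a lamination. If the lamination is non-orientable, the error has a
fixed point on it, and we can then make it preserve a finite graph
(Section~\ref{s:graph}). Two such errors are approximately conjugate to each
other. Finally, the discrepancy in the approximate conjugacy is carried along
leaves to small disks, where it is cancelled exactly
(Sections~\ref{s:sum} and~\ref{s:per}).

We do not settle the flatness question for all bundles; what is left is
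described in Section~\ref{s:final}. Our holonomy groups are built from
dissipative maps, so we make no claim about area-preserving holonomy.

\section{Lifts of products of commutators}\label{s:lifts}

All homeomorphisms preserve orientation, and closeness refers to the uniform
topology unless we say otherwise. We use without further comment that a
homeomorphism of a surface can be approximated by diffeomorphisms, also
relative to a set near which it is already smooth~\cite{Munkres}. For an open
disk $A$, the group $\Diff_cA$ of compactly supported diffeomorphisms is
connected~\cite{Smale}, and each of its elements is a product of two
commutators~\cite{BIP}. We put $[x,y]=xyx^{-1}y^{-1}$ and $x_*y=xyx^{-1}$,
and we write $\sim$ for conjugacy by an element of $\Diff_0\Sg$.

Let $\alpha_1,\beta_1,\dots,\alpha_h,\beta_h\in\Mg$ and
$w=[\alpha_1,\beta_1]\cdots[\alpha_h,\beta_h]$. A \emph{lift} is a choice of
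homeomorphisms $a_i,b_i$ representing $\alpha_i,\beta_i$. It is \emph{smooth}
if these are diffeomorphisms. Its \emph{boundary value} is
$$
W=[a_1,b_1]\cdots[a_h,b_h] .
$$
For $0\leq j\leq 4h$, let $u_j$ be the product of the first $j$ letters of
this word. Thus $u_0=\id$, $u_1=a_1$, $u_2=a_1b_1$ and $u_{4h}=W$. For a
closed set $X\subset\Sg$ we put
$$
X_j=u_j^{-1}(X).
$$
A diffeomorphism is \emph{attained} if it is the boundary value of a smooth
lift. This property is invariant under $\sim$. It is also unaffected if we
change the generators by an automorphism of the free group which fixes the
product of commutators.

\begin{lemma}\label{l:slide}
Given a lift, an index $j$ and a homeomorphism $\ep$ isotopic to the identity,
one can multiply the $a_i,b_i$ on both sides by elements of
$\{\id,\ep,\ep^{-1}\}$ so that the boundary value becomes
$(u_j)_*(\ep^{-1})\,W\ep$.
\end{lemma}
\begin{proof}
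For $h=1$ and $j=0,1,2,3$, replace $(a,b)$ respectively by
$$
(\ep^{-1}a\ep,\ \ep^{-1}b\ep),\quad (a,\ \ep^{-1}b),\quad
(a\ep,\ \ep^{-1}b),\quad (a\ep,\ \ep^{-1}b\ep).
$$
In general, do this in the commutator containing the position $j$, and
replace each later generator $c$ by $\ep^{-1}c\ep$. For $j=4h$ there is
nothing to do.
\end{proof}

The next lemma lets us work with homeomorphisms and smooth them only at the
end.

\begin{lemma}\label{l:open}
Suppose that a lift and a closed set $X$ satisfy $\bigcap_jX_j=\emptyset$.
There is a compact set $Q\subset\Sg\setminus X$ with the following property.
Given $\delta>0$, for each diffeomorphism $V$ sufficiently close to $W$ there
is a smooth lift, $\delta$-close to the given one, with boundary value
$\eta V$, where $\eta$ is supported in $Q$ and $\delta$-close to the identity.
\end{lemma}
\begin{proof}
Cover $\Sg$ by open sets $O_0,\dots,O_{4h}$ with
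$\overline{O_j}\cap X_j=\emptyset$, and let $Q\subset\Sg\setminus X$ be a
compact neighborhood of $\bigcup u_j(\overline{O_j})$. Approximate the lift by
a smooth one, with boundary value $W^0$. By the $C^0$-fragmentation lemma for
surface diffeomorphisms~\cite[Proposition~A.1]{Militon}, the small
diffeomorphism $(W^0)^{-1}V$ is a product $\ep_0\cdots\ep_{4h}$ of small
diffeomorphisms with $\ep_j$ supported in $O_j$. Apply Lemma~\ref{l:slide} to
$(0,\ep_0),\dots,(4h,\ep_{4h})$ in turn. All the intermediate lifts are close
to the given one. Hence the $j$th step multiplies the boundary value on the
right by $\ep_j$, and on the left by a small diffeomorphism supported in $Q$.
\end{proof}

If the support is small, the word $u_j$ in Lemma~\ref{l:slide} can be replaced
by a much more general one.

\begin{lemma}\label{l:arc}
Let $p\neq q$ lie in the same orbit of the group generated by a lift. There
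are a word $u$ in the generators with $u(p)=q$ and an open disk $A\ni p$ such
that the following holds. For every smooth lift close enough to the given one,
with corresponding values $W'$ and $u'$, and for every $\zeta\in\Diff_cA$, the
diffeomorphism $W'\zeta\,u'_*(\zeta^{-1})$ is attained.
\end{lemma}
\begin{proof}
The lift defines a topologically flat bundle over the surface $S$ of genus $h$
with one boundary circle, based on $\partial S$. The points $p$ and $q$ lie on
the boundary of one leaf. Join them by a properly embedded arc in this leaf
whose projection $c$ to $S$ is a generic immersion, and let $u$ be the word
given by $c$. Over each of the finitely many double points of $c$, including
the base point, the arc passes through two different points of the fiber. So
for a small disk $A$, and for all nearby lifts, the two copies of $A$
transported along $c$ to such a fiber are disjoint.

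Cut the flat bundle of the smooth lift along $c$, and reglue it by the
parallel transport of $\zeta$. At a double point the two gluing maps have
disjoint supports and so commute. The result is therefore again a flat bundle
over $S$. Its holonomies differ from the old ones by conjugates of
$\zeta^{\pm1}$, so they form a smooth lift. The boundary loop crosses the two
ends of $c$ with opposite signs, which gives the stated boundary value.
\end{proof}

\section{Laminations and invariant graphs}\label{s:graph}

We refer to~\cite{CB,FLP} for geodesic laminations and measured foliations.
Mapping classes act on geodesic laminations by straightening. The complement
of a minimal filling lamination consists of finitely many ideal polygons,
whose sides are the \emph{boundary leaves}.

\begin{lemma}\label{l:lam}
A reducible class $\psi\in\Mg$ of finite order preserves a minimal filling
lamination $\la$ which has finite stabilizer in $\Mg$ and has no
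$\psi$-invariant orientation. Every element of this stabilizer is reducible.
\end{lemma}
\begin{proof}
Realize $\psi$ by a conformal automorphism, and let the quotient have genus
$\gamma$ and $k$ cone points. Then $2\gamma+k>3$: the case $(0,3)$ is excluded
by reducibility, and $(1,1)$ does not occur for cyclic coverings. Quadratic
differentials on the quotient with at most simple poles at the cone points
form a space of dimension $3\gamma-3+k>\gamma$. So one of them is not the
square of a holomorphic $1$-form. Pull it back to $\Sg$. Its directional
foliations are $\psi$-invariant and have no invariant orientation. All but
countably many have no saddle connections, and these give uncountably many
distinct minimal filling laminations. A class of infinite order preserving
such a lamination is pseudo-Anosov, and preserves only two of them. Hence some
stabilizer is a torsion subgroup of $\Mg$, and so is finite.

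An element of the stabilizer preserves a transverse measure, by averaging, and
therefore fixes a ray in Teichm\"uller space. Its quotient orbifold is not
rigid, so it is reducible.
\end{proof}

\begin{lemma}\label{l:pair}
Let $\la\neq\mu$ be minimal filling geodesic laminations.
\begin{enumerate}
\item Each $\alpha\in\Mg$ is represented by a homeomorphism which takes
$(\la,\mu)$ onto $(\alpha\la,\alpha\mu)$.
\item If the diffeomorphisms $\sigma,\sigma'$ are sufficiently $C^1$-close to
the identity, then some homeomorphism isotopic to the identity takes
$(\la,\mu)$ onto $(\sigma(\la),\sigma'(\mu))$.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the construction of~\cite[Lemma~6.1]{CB}. The laminations share no
leaf, so they cross at angles bounded away from zero. In the universal cover
their leaves correspond, equivariantly and continuously, to those of the
target pair. Two leaves cross if and only if the corresponding leaves do, and
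then exactly once. In~(1) this is read off from the endpoints at infinity, and
in~(2) it follows from uniform transversality. The order of the crossings on a
leaf is determined by which leaves separate which. We obtain an equivariant
homeomorphism between the two intersection sets which is monotone along every
leaf. As in~\cite{CB}, extend it linearly over the remaining leaf segments,
and then over the complementary regions of $\la\cup\mu$. These are compact
polygons, and all but finitely many are quadrilaterals, on which one
interpolates linearly between the sides.
\end{proof}

For the rest of this section, let $f$ be an isometry of order $n\geq1$ of a
hyperbolic metric on $\Sg$. Suppose that $\psi=w\,[f]$ also has order $n$ and
is reducible, and let $\la$ be given by Lemma~\ref{l:lam}. For
Theorem~\ref{th:sum} only the case $f=\id$, $w=1$ is needed.

A point $v$ of period $n$ of a homeomorphism $\ph$ is a \emph{sink} if it has
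a compact neighborhood $T$ with $\ph^n(T)\subset\Int T$ and
$\bigcap_k\ph^{nk}(T)=\{v\}$. Periods are always least periods. A
\emph{face} of a graph in $\Sg$ is a component of its complement.

\begin{proposition}\label{p:graph}
Suppose that some $\alpha_i$ or $\beta_i$ does not preserve $\la$, and let
$P\subset\Sg$ be finite. After a change of generators, there are a lift and a
finite graph $K\subset\Sg$, whose faces are disks, such that $\ph=Wf$ has the
following properties.
\begin{enumerate}
\item[(a)] $\ph$ preserves $K$, every vertex has period $n$, and $\ph^n$
preserves each oriented edge.
\item[(b)] $\bigcap_jK_j=\emptyset$.
\item[(c)] The interiors of the edges contain a non-empty finite invariant set
$Z$ of sinks of period $n$. The points of $a_1(P)$, and for $n=1$ those of
$a_1(P\cup Z)$, lie outside $K$, belong to distinct $\ph$-orbits, and are
attracted to $Z$.
\end{enumerate}
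\end{proposition}

\begin{proof}
\emph{Step 1: an invariant lamination.}
Put $\la_j=[u_j]^{-1}\la$, a geodesic lamination. Then $\la_0=\la$ and
$\la_{4h}=f(\la)$. The first two generators act by
$$
\alpha_1:(\la_1,\la_2)\mapsto(\la_0,\la_3),\qquad
\beta_1:(\la_2,\la_3)\mapsto(\la_1,\la_4),
$$
and the others act in the same pattern.

We first arrange that $\la_1\neq\la_2\neq\la_3$, which means that neither
$\alpha_1$ nor $\beta_1$ fixes $\la_2=(\alpha_1\beta_1)^{-1}\la$. By moving a
handle to the front and conjugating those that it passes, we may assume that
$\alpha_1$ and $\beta_1$ do not both fix $\la$. Then they do not both fix
$\la_2$. If $\alpha_1$ fixes $\la_2$, replace it by $\alpha_1\beta_1$. If
$\beta_1$ does, replace it by $\beta_1\alpha_1$. The commutator is unchanged,
and neither new generator fixes the new $\la_2$.

For $j=1,2,3$ let $L_j$ be the image of $\la_j$ under a generic $C^1$-small
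diffeomorphism, and put $L_j=\la_j$ for the other $j$. We require that
\begin{itemize}
\item $L_1\cup L_2$ misses $P$ and a dense subset of each boundary leaf of
$\la$;
\item $\la$ misses a dense subset of $L_1$ and a dense subset of $L_2$;
\item $L_1\cap L_2\cap L_3=\emptyset$.
\end{itemize}
These hold for almost all parameters in a finite-dimensional family of
diffeomorphisms with submersive evaluation maps. Indeed, a geodesic lamination
meets transversals in sets of box dimension zero~\cite{BS}, so it has box
dimension one. The first two conditions ask it to avoid countably many points,
and the last asks $L_3$ to avoid $L_1\cap L_2$, which has box dimension zero.

Each generator now has to be prescribed on just two laminations. By
Lemma~\ref{l:pair}, used with an auxiliary lamination when the two coincide,
there is a lift with $u_j^{-1}(\la)=L_j$ for all $j$. Thus $\ph(\la)=\la$.

\smallskip
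\emph{Step 2: local modifications.}
Replacing $a_1$ by $a_1\ep$, respectively $b_1$ by $b_1\ep$, changes $\ph$
into
\begin{equation}\label{e:mod}
(u_1)_*(\ep)\,(u_2)_*(\ep^{-1})\,\ph,\qquad\text{respectively}\qquad
(u_2)_*(\ep)\,(u_3)_*(\ep^{-1})\,\ph .
\end{equation}
Let $X$ be a closed $\ph$-invariant set with $X_1\cap X_2\cap X_3=\emptyset$.
Each point of $X$ has a disk neighborhood $O$ such that $u_2^{-1}(\overline O)$
misses $X_1$ or misses $X_3$. Let $\tau$ be a homeomorphism supported in $O$
which preserves $X$. In the first case use the first replacement, with
$\ep=u_2^{-1}\tau^{-1}u_2$. In the second case use the second, with
$\ep=u_2^{-1}\tau u_2$. We conclude:
\begin{quote}
$(*)$ \emph{The lift can be changed, keeping all the $X_j$, so that the new
$\ph$ agrees with $\tau\ph$ near $X$.}
\end{quote}
If $\tau$ is small then so is the change, and the same disks $O$ can be used
again.

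\smallskip
\emph{Step 3: the graph.}
The homeomorphism $\ph^n$ is isotopic to the identity, and its canonical lift
to the universal cover preserves each leaf of $\la$. This lift has a fixed
point on some leaf. Otherwise the direction of displacement would be an
orientation of $\la$, and it would be invariant under $\ph$, which commutes
with $\ph^n$.

Let $O$ be a small flow box around the image of this fixed point, as in Step~2
for $X=\la$. Only finitely many leaves are preserved by some $\psi^k$ with
$0<k<n$, since in a $\psi$-invariant metric such a leaf contains a fixed point
of $\psi^k$. Choose $z\in\la$ on none of these leaves, and so close to the
fixed point that $z$ and $\ph^n(z)$ lie in one plaque of $O$. Near $\ph^n(z)$
the map $\ph^{-n}$ preserves each oriented plaque. So its germ extends to a
plaque-preserving homeomorphism $\tau$, supported in a thin box around the
segment from $\ph^n(z)$ to $z$. We take the box to miss $\ph^k(z)$ for
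$0<k<n$. After applying $(*)$, we have $\ph^n=\id$ near $z$. By moving $z$
slightly within $\la$, we may also assume that $z\notin L_1\cup L_2$ and
$u_1^{-1}(z),u_2^{-1}(z)\notin\la$.

Let $J$ be a short transversal through $z$ with endpoints outside $\la$, and
let $\mathcal J$ be the union of the disjoint arcs
$J,\ph(J),\dots,\ph^{n-1}(J)$. By minimality, $\mathcal J$ cuts $\la$ into
arcs of bounded length. These form finitely many maximal parallel families,
each spanning a rectangle, and $\ph$ permutes the families. Let $K$ consist of
$\mathcal J$, with its free ends deleted, and the two outermost arcs of each
family. These arcs lie on boundary leaves. A face of $K$ is either a rectangle
or a piece of an ideal polygon cut along arcs, so it is a disk. This
gives~(a). If $J$ is short enough, then
\begin{enumerate}
\item[(i)] $K_1\cap K_2\cap K_3=\emptyset$ and
$P\cap(K_1\cup K_2)=\emptyset$;
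\item[(ii)] every face of $K_2$ meets $K_1$;
\item[(iii)] for $n=1$, the set $K\setminus(K_1\cup K_2)$ is dense in $K$.
\end{enumerate}
Here (i) holds because $K_j$ lies close to $L_j$. For (ii), note that the
points $\ph^k(z)$, $0\leq k<n$, lie on distinct leaves, so the edges contained
in leaves become arbitrarily long as $J$ shrinks. Each face is adjacent to
such an edge, and by minimality any two sufficiently long leaf segments of
$L_1$ and $L_2$ cross. For (iii), note that $J$ misses $K_1\cup K_2$, while
$u_1^{-1}(J)$ and $u_2^{-1}(J)$ miss $\la$. On the other edges the claim then
follows from the first condition in Step~1.

The remaining modifications keep all the $K_j$, so (i)--(iii) persist. In
particular (b) holds.

\smallskip
\emph{Step 4: the sinks.}
Perturb $\ph|_K$, keeping its action on vertices and edges, so that its $n$th
power has finitely many fixed points, alternately repelling and attracting
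along each edge. We take the vertices to be repelling, and likewise the points
of period less than $n$, of which there is one in each edge reversed by a
power of $\ph$. Let $Z$ be the set of attracting points. By (iii) we can
assume that $Z\cap(K_1\cup K_2)=\emptyset$ if $n=1$. This perturbation is a
product of small homeomorphisms of $K$ supported in the disks of Step~2, and
each factor extends to a small homeomorphism of its disk. So it is realized by
$(*)$ with $X=K$.

Apply $(*)$ once more near each orbit in $Z$, with $\tau$ fixing $K$ pointwise
and contracting strongly towards it. The points of $Z$ are now sinks. Their
basin $\Omega$ is open and contains all but finitely many points of $K$.

\smallskip
\emph{Step 5: reaching the basin.}
If $n=1$, add $Z$ to $P$. Let $p\in P$, let $\Phi$ be the face of $K_2$
containing it, and let $C$ be its component in $\Phi\setminus K_1$. By (ii),
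and because finite sets do not separate $\Phi$, the frontier of $C$ in $\Phi$
is an infinite subset of $K_1\setminus K_2$. Choose $y_p$ in this frontier
with $u_1(y_p)\in\Omega$, and choose $p'\in C$ close to $y_p$. We do this so
that the points $u_1(p')\in\Omega\setminus K$ lie on distinct orbits.

The set
$$
Y=\{\ph^k(u_1(p')) : k\geq1,\ p\in P\}
$$
is closed and discrete in $\Sg\setminus K$. It lies in an arbitrarily small
neighborhood of $K$ if each $p'$ is close enough to $y_p$. We may therefore
assume that it contains none of the points $u_1(p)$, $u_2(p)$, $u_2(p')$, and
by construction it contains no $u_1(p')$. Hence there is a homeomorphism
$\ep$, isotopic to the identity and supported away from
$$
K_1\cup K_2\cup u_1^{-1}(Y)\cup u_2^{-1}(Y),
$$
with $\ep(p)=p'$ for all $p\in P$. Replace $a_1$ by $a_1\ep$.
By~\eqref{e:mod}, the map $\ph$ is unchanged near $K$ and along the forward
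orbits of the points $u_1(p')$. These points are the images of $P$ under the
new $a_1$. This proves~(c).
\end{proof}

\section{Proof of Theorem~\ref{th:sum}}\label{s:sum}

The monodromy of a fiber sum is given by two systems of mapping classes as in
Section~\ref{s:lifts}, both with $w=1$. Let $\mathcal R_1$ be the set of
diffeomorphisms attained by the first system, and $\mathcal R_2$ the set of
\emph{inverses} of those attained by the second. We have to show that
$\mathcal R_1\cap\mathcal R_2\neq\emptyset$.

Choose $\la$ by Lemma~\ref{l:lam} for $\psi=1$. If one of the generators
preserves $\la$, it is reducible and of finite order. Then the bundle is flat
by Theorem~\ref{th:per}, whose proof in Section~\ref{s:per} does not use the
present section. So we may apply Proposition~\ref{p:graph}, with $f=\id$, to
both systems.

\subsection{Preparing the summands}
Consider one of the two systems. For $v\in Z$ let $s(v)\in Z$ be the sink
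which attracts $a_1(v)$, and choose $v$ periodic under $s$. Starting from $v$
and applying alternately $a_1$ and high powers of $W$, we reach a point
$q\notin K$ which is attracted to $v$ itself. Lemma~\ref{l:arc} gives a word
$u$ with $u(v)=q$ and a disk $A\ni v$.

Let $E\subset\Sg\setminus K$ be a closed disk around $q$ whose forward
iterates under $W$ are pairwise disjoint and converge to $v$. Take the set $Q$
of Lemma~\ref{l:open} for $X=K$. Enlarge it to a union of smooth closed disks,
one in each face, whose interior contains $E\cup Q\cup W^{-1}(Q)$. The error
$\eta$ of that lemma can then be written on either side of $V$. Finally shrink
$A$ so that
$$
A\cap Q=\emptyset,\qquad u(\overline A)\subset\Int E .
$$
We denote these data for the two systems by $K^{(i)},v_i,A_i,E_i,Q_i$, where
$i=1,2$. Let $\ph_1$ be the first boundary value and $\ph_2$ the inverse of
the second.

\subsection{A common blow-up}

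\begin{lemma}\label{l:blow}
There are a homeomorphism $H$ of $\Sg$ isotopic to the identity, and maps
$\pi_1,\pi_2:\Sg\to\Sg$ which are uniform limits of homeomorphisms isotopic to
the identity, such that:
\begin{enumerate}
\item $\pi_iH=\ph_i\pi_i$, and $\pi_i$ is injective over
$\Sg\setminus K^{(i)}$.
\item $\pi_1$ maps $\pi_2^{-1}(\Sg\setminus K^{(2)})$ to $v_1$, and $\pi_2$
maps $\pi_1^{-1}(\Sg\setminus K^{(1)})$ to $v_2$.
\item The set $\pi_1^{-1}(v_1)\cap\pi_2^{-1}(v_2)$ contains an arc $c$ such
that the disks $H^k(\pi_1^{-1}E_1)$ and $H^{-k}(\pi_2^{-1}E_2)$ converge to
its two ends as $k\to\infty$.
\item The same set contains disjoint smooth closed disks $U_0,\dots,U_4$, away
from $c$, near which $H$ is a diffeomorphism, with $U_j=H^j(U_0)$ and
$H^5=\id$ on $U_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Make $v_i$ a vertex of $K^{(i)}$. Cut $\Sg$ along this graph, insert a band
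$e\times[0,1]$ for each edge $e$, and fill the hole at each vertex with a
disk. The faces become disjoint closed disks, joined by the bands. Let $\pi_i$
collapse the bands to the edges and the vertex disks to the vertices. It is a
limit of homeomorphisms, which we use to identify the new surface with $\Sg$
up to isotopy. Define $H_i$ to be $\ph_i$ on the faces, $\ph_i|_e\times\id$ on
the bands, and the identity on the vertex disks. Then $H_i$ is isotopic to the
identity and $\pi_iH_i=\ph_i\pi_i$. The iterates of $E_i$ converge to a point
$c_i$ where a face touches the vertex disk $D_i=\pi_i^{-1}(v_i)$.

We now superimpose the two decompositions. In the first, choose disjoint small
disks in $\Int D_1$, one for each face of the second. Join $c_1$ by an arc
through $D_1$ to the disk belonging to the face which contains $E_2$. Do the
same in the second decomposition with the roles exchanged. In each picture the
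faces, the small disks and the arc form the same configuration of disjoint
disks, two of them joined by an arc. After an isotopy the two configurations
coincide. Then all faces of the first decomposition lie in $\Int D_2$, all
faces of the second lie in $\Int D_1$, and an arc $c\subset D_1\cap D_2$ joins
$c_1$ to $c_2$.

Keeping this configuration fixed, make the bands thin away from their ends and
put them in general position. We can arrange that two bands meet only in
squares
$$
e\times I=I'\times e',\qquad I,I'\subset(0,1),
$$
on which the product structures agree as indicated. On such a square $H_1$
changes only the $e$-coordinate and $H_2$ only the $e'$-coordinate. Outside
the squares no point is moved by both. So $H_1$ and $H_2$ commute. Moreover
$H_2$ moves each point within its $\pi_1$-fiber: on a square it moves along
$I$, and elsewhere within a vertex disk of the first decomposition. Thus
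$\pi_1H_2=\pi_1$, and likewise $\pi_2H_1=\pi_2$.

The map $H=H_1H_2$ satisfies (1)--(3). It is the identity on $D_1\cap D_2$,
which has interior points. Altering it on a small disk there, away from $c$,
gives~(4).
\end{proof}

Choose a connected open neighborhood of $c$ in
$\pi_1^{-1}(A_1)\cap\pi_2^{-1}(A_2)$ which misses the $U_j$. The disks in~(3)
are disjoint from one another and from $c$. Remove the finitely many which are
not contained in the neighborhood, and pass to the component containing $c$.
This component contains almost all the disks, and removing finitely many of
them does not disconnect it. Hence there are $N_1,N_2\geq1$ and a compact
connected subsurface
$$
\Theta\subset\pi_1^{-1}(A_1)\cap\pi_2^{-1}(A_2)
$$
which contains $H^{N_1}(\pi_1^{-1}E_1)$ and $H^{-N_2}(\pi_2^{-1}E_2)$ in its
interior, and which misses the $U_j$ and all earlier disks of the two
sequences.

Approximate $\pi_i$ by $\theta_i\in\Diff_0\Sg$. Then approximate $H$, without
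changing it on the $U_j$, by a diffeomorphism which we still call $H$. By~(1),
$(\theta_i)_*H$ is as close to $\ph_i$ as we wish. So Lemma~\ref{l:open}
applies to both systems, and Lemma~\ref{l:arc} applies to the smooth lifts
that it produces.

From now on we transport the data of the $i$th system by $\theta_i^{-1}$,
keeping the names $A_i,E_i,Q_i$. We obtain diffeomorphisms $\eta_i$ supported
in $\Int Q_i$, and embeddings $\iota_i:A_i\to E_i\subset\Int Q_i$ given by the
words $u$, such that
\begin{equation}\label{e:R}
H\eta_i\,\zeta\,(\iota_i)_*(\zeta^{-1})\in\mathcal R_i
\qquad\text{for all }\zeta\in\Diff_cA_i .
\end{equation}
We still have $A_i\cap Q_i=\emptyset$. If the approximations are good enough,
then by (2) and (4)
$$
Q_2\subset A_1,\qquad Q_1\subset A_2,\qquad
\Theta\cup U_0\cup\dots\cup U_4\subset A_1\cap A_2 .
$$
Since $\theta_i^{-1}$ tends to $\pi_i^{-1}$ uniformly on compact subsets of
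the faces, the $\eta_i$ remain small after transport. Hence we may assume that
$G_0=H\eta_1\eta_2$ has the following property. The disks
\begin{equation}\label{e:disks}
G_0^k(E_1)\quad(0\leq k\leq N_1),\qquad G_0^{-k}(E_2)\quad(0\leq k\leq N_2)
\end{equation}
are disjoint from one another and from the $U_j$, the last disk of each list
lies in $\Int\Theta$, and the others miss $\Theta$. Nothing below is required
to be small.

\subsection{Cancelling the errors}
Choose disjoint unions of closed disks $R_1,R_2\subset\Int U_0$, diffeomorphic
to $Q_1$ and $Q_2$ respectively, and put
\begin{align*}
Y_1&=Q_2\cup R_1\cup U_1\cup\dots\cup U_4\subset A_1,\\
Y_2&=Q_1\cup R_2\cup U_1\cup\dots\cup U_4\subset A_2 .
\end{align*}
Identify each $U_j$ with $U_0$ by $H^j$. Let $\chi:Y_1\to Y_2$ be an
orientation-preserving diffeomorphism which maps $Q_2$ to $R_2$, maps $R_1$ to
$Q_1$, and maps $U_j$ to $U_{5-j}$ by this identification. Since $\Theta$ is
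connected, there is $\gamma\in\Diff_0\Sg$, supported in $\Int\Theta$, with
$$
\gamma\,G_0^{N_1}\iota_1=G_0^{-N_2}\iota_2\,\chi\qquad\text{on }Y_1 .
$$
Put
$$
\eta_i'=\eta_i\,(\iota_i)_*(\gamma^{-1}),\qquad G=H\eta_1'\eta_2'\gamma .
$$
The maps $\eta_1',\eta_2',\gamma$ are supported in the disjoint sets
$Q_1,Q_2,\Theta$, so they commute. We have $G=G_0\gamma$ outside
$\iota_1(\Theta)\cup\iota_2(\Theta)\subset E_1\cup E_2$, and $Y_1$ misses
$\Theta$. Following the disks~\eqref{e:disks}, we find that
\begin{equation}\label{e:link}
G^N\iota_1=\iota_2\,\chi\qquad\text{on }Y_1,\qquad N=N_1+N_2 .
\end{equation}

Let $x_1,\dots,x_4\in\Diff_c(\Int U_0)$ be unknowns. Define $\xi_1$ and
$\xi_2$, supported in $\bigcup U_j$, by
$$
\begin{array}{c|ccccc}
 & U_0&U_1&U_2&U_3&U_4\\ \hline
\xi_1& z_1=\chi^{-1}_*\eta_1' &x_1&x_2&x_3&x_4\\
\xi_2& z_2=\chi_*\eta_2' &x_4&x_3&x_2&x_1
\end{array}
$$
Then $\eta_2'\xi_1$ is supported in $Y_1$, and
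$\chi_*(\eta_2'\xi_1)=\eta_1'\xi_2$. Apply~\eqref{e:R} with
$\zeta=\gamma\eta_2'\xi_1$ for $i=1$, and with $\zeta=\gamma\eta_1'\xi_2$ for
$i=2$. This gives
\begin{align*}
G\xi_1\kappa_1&\in\mathcal R_1, & \kappa_1&=(\iota_1)_*(\eta_2'\xi_1)^{-1},\\
G\xi_2\kappa_2&\in\mathcal R_2, & \kappa_2&=(\iota_2)_*(\eta_1'\xi_2)^{-1}.
\end{align*}
The $\kappa_i$ are supported outside the invariant set $\bigcup U_j$, and
there $G\xi_1=G$. So~\eqref{e:link} shows that $(G\xi_1)^N$ conjugates
$G\xi_1\kappa_1$ to $G\xi_1\kappa_2$. Hence $G\xi_1\kappa_2\in\mathcal R_1$.

The maps $G\xi_1$ and $G\xi_2$ are conjugate by a diffeomorphism supported in
$\bigcup U_j$ as soon as their return maps to $U_0$ agree, that is, when
$$
x_4x_3x_2x_1z_1=x_1x_2x_3x_4z_2 .
$$
With $y_j=x_{5-j}^{-1}$ this equation reads
$$
z_2z_1^{-1}=y_1y_2y_3y_4y_1^{-1}y_2^{-1}y_3^{-1}y_4^{-1}
=[y_1,y_2]\,[y_2y_1y_3,\ y_4y_1^{-1}y_2^{-1}].
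$$
It has a solution, because $z_2z_1^{-1}$ is a product of two commutators in
$\Diff_c(\Int U_0)$. The conjugating map commutes with $\kappa_2$, so
$G\xi_1\kappa_2\sim G\xi_2\kappa_2$. Thus $\mathcal R_1$ meets $\mathcal R_2$,
and Theorem~\ref{th:sum} is proved.

\section{Proof of Theorem~\ref{th:per}}\label{s:per}

Complete the given curve to a standard system of generators, so that the
monodromy satisfies $[\alpha_0,\beta_0]\,w=1$. Here $w$ is as in
Section~\ref{s:lifts}, possibly empty, and $\alpha_0$ is reducible of order
$n$. Represent $\alpha_0$ by a hyperbolic isometry $f$. The class
$$
\psi=w\alpha_0=\beta_0\alpha_0\beta_0^{-1}
$$
is also reducible of order $n$. Choose $\la$ for it by Lemma~\ref{l:lam}.

Recall that isotopic diffeomorphisms of finite order are conjugate in
$\Diff_0\Sg$, for instance by the harmonic map between invariant hyperbolic
metrics. The corresponding statement holds for homeomorphisms.

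Suppose first that all $\alpha_i,\beta_i$ with $i\geq1$ preserve $\la$.
Together with $\alpha_0=w^{-1}\psi$ they then generate a finite group, which
we realize by isometries~\cite{Kerckhoff}. Now $Wf$ has finite order, so it
equals $b_0fb_0^{-1}$ for some diffeomorphism $b_0$ representing $\beta_0$,
and the bundle is flat.

In the remaining case we apply Proposition~\ref{p:graph}. For $P$ we take a
non-empty finite $f$-invariant set containing all points with non-trivial
stabilizer in $\langle f\rangle$. Fix a vertex $v_0$ of $K$ and
representatives $v_1,\dots,v_l$ of the orbits in $Z$. We need two lemmas. The
first is in the spirit of~\cite{Militon2}, where homeomorphisms are conjugated
close to the identity; see also~\cite{LPSW}.

\begin{lemma}\label{l:conj}
Let $Q\subset\Sg\setminus K$ be compact and let $\varepsilon>0$. There is a
diffeomorphism $\theta_0$ representing $\beta_0^{-1}$ such that
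$(\theta_0)_*\ph$ is $\varepsilon$-close to $f$, the set $\theta_0(Q)$ lies in
the $\varepsilon$-neighborhood of $P$, and
$\theta_0(v_0),\dots,\theta_0(v_l)$ lie in the $\varepsilon$-ball around
$v_0$.
\end{lemma}
\begin{proof}
The conditions are open, so it suffices to find a homeomorphism. Subdivide $K$
at $Z$ and at the points of period less than $n$. Then each orbit of edges has
$n$ elements. Parametrize the edges equivariantly and the closed faces by unit
disks. Let $r$ be the homeomorphism which permutes the cells as $\ph$ does, is
linear on edges, and is conical on faces. It has order $n$ and is isotopic to
$\ph$. So $\chi_*r=f$ for a homeomorphism $\chi$ representing $\beta_0^{-1}$.

The center of a face with non-trivial stabilizer is sent by $\chi$ into $P$.
The other centers and the $v_i$ lie on free orbits. Since the complement of
the non-free orbits is connected, isotopies commuting with $f$ move finitely
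many free orbits to any prescribed ones. We may thus assume that $\chi$ maps
all centers close to $P$ and all the $v_i$ close to $v_0$. It remains to
conjugate $\ph$ arbitrarily close to $r$ by a homeomorphism which preserves
each cell and carries $Q$ close to the centers.

An increasing homeomorphism of a compact interval has conjugates arbitrarily
close to the identity. Apply this to $\ph^n$ on one edge $e$ of each orbit,
with conjugating map $\sigma$, and use $r^k\sigma\ph^{-k}$ on $\ph^k(e)$ for
$0<k<n$. Extend conically over the faces. After this conjugation $\ph$ is
close to $r$ on the boundaries of the faces.

Let $D_t$ be the union of the disks of radius $t$ in all the faces. Choose
$t_0<1$ so that $D_{t_0}$ contains the image of $Q$, and so that outside
$D_{t_0}$ the angular coordinates of $\ph$ and $r$ are close. Then choose
$t_0<t_1<\dots<t_M<1$ with $\ph^{\pm1}(D_{t_k})\subset D_{t_{k+1}}$. Conjugate
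by the radial homeomorphism which sends $t_k$ to $(k+1)/(M+2)$. The resulting
map changes radii by at most $2/(M+2)$, and its angular coordinate is close to
that of $r$ outside $D_{1/(M+2)}$. For large $M$ this is what we need.
\end{proof}

The second lemma absorbs an error into a commutator. It uses the device,
familiar from~\cite{BIP}, of merging commutators with disjoint supports.

\begin{lemma}\label{l:absorb}
Let $x,y\in\Diff_+\Sg$. Let $U$ be an open disk such that
$U,x(U),\dots,x^{2n-1}(U)$ are disjoint and $x^{2n}=y=\id$ on $U$. Let $E$ be
a finite union of disjoint open disks with $x^k(E)\cap E=\emptyset$ for all
$k\geq1$. Suppose that each component of $E$ has infinitely many forward
$x$-iterates which $y$ maps into $x^n(U)$. Then for every diffeomorphism
$\kappa$ with compact support in $E$ there are $x',y'$, isotopic to $x,y$,
with $\kappa\,[x,y]\sim[x',y']$.
\end{lemma}
\begin{proof}
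For $\kappa',\kappa''\in\Diff_0\Sg$, direct computation gives
\begin{align}
\kappa'\kappa''\,[x,y]&\sim
\kappa''\,(x_*\kappa')\,[x,\kappa'^{-1}y],\label{e:m1}\\
(x_*\kappa')\,[x,y]&=\big((x\kappa'y)_*\kappa'\big)\,[x\kappa',y].
\label{e:m2}
\end{align}
The $x$-orbit of $E$ is wandering, so it misses
$\widehat U=\bigcup_kx^k(U)$.

Write $\kappa=\kappa_1\cdots\kappa_t$, where $\kappa_i$ is a commutator in
$\Diff_cE_i$ for a component $E_i$ of $E$. Choose $k_1>\dots>k_t\geq0$ with
$yx^{k_i}(E_i)\subset x^n(U)$. Use~\eqref{e:m1} to move $\kappa_1$ forward
$k_1+1$ times, then $\kappa_2$ forward $k_2+1$ times, and so on. This is
possible because, after its first move, the factor being moved commutes with
all the others. In the process $y$ is multiplied on the left by maps supported
in the orbit of $E$, so it does not change on $y^{-1}(\widehat U)$.

The factors now have disjoint supports. Their product is therefore
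$x_*\kappa'$, where $\kappa'$ is a single commutator of diffeomorphisms
supported in $\bigcup x^{k_i}(E_i)$. Apply~\eqref{e:m2}. This does not change
$x$ on $\widehat U$, and it turns the error into a commutator in
$\Diff_c(x^{n+1}(U))$. After $n-1$ further applications of~\eqref{e:m1}, which
do not change $y$ on $U$, the error is $[\tau,\sigma^{-1}]$ with
$\sigma,\tau\in\Diff_cU$.

The product $\hat\tau=\prod_{k=0}^{2n-1}(x^k)_*\tau$ commutes with $x$, and
$y$ commutes with $\Diff_cU$. Hence
$$
[\sigma x,\ y\hat\tau]=\sigma\,[x,y]\,\tau\sigma^{-1}\tau^{-1}
\sim[\tau,\sigma^{-1}]\,[x,y],
$$
as required.
\end{proof}

We can now finish the proof. Let $Q$ be given by Lemma~\ref{l:open} for $X=K$.
By Proposition~\ref{p:graph}(c) we can choose a union $E$ of small disjoint
open disks around $a_1(P)$, a compact neighborhood $A$ of $P$, a compact
neighborhood $T$ of $Z$ disjoint from $Q\cup\overline E$, and an integer $N$,
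such that
\begin{equation}\label{e:robust}
\begin{gathered}
a_1(A)\subset E,\qquad \ph(T)\cup\ph^N(\overline E)\subset\Int T,\\
\ph^k(\overline E)\cap\overline E=\emptyset\quad(1\leq k\leq N).
\end{gathered}
\end{equation}
We take $T$ to be a disjoint union of neighborhoods of the individual sinks,
each contained in the basin of its sink under $\ph^n$. Choose $\delta$ so
that~\eqref{e:robust} survives perturbations of $a_1$ and $\ph$ of size
$2\delta$. Then choose a small $\varepsilon<\delta$ so that $A$ contains the
$3\varepsilon$-neighborhood of $P$, and so that Lemma~\ref{l:open} applies,
for this $\delta$, to $V=\ph'f'^{-1}$ whenever the diffeomorphisms $\ph'$ and
$f'$ are $5\varepsilon$-close to $\ph$ and $f$. Let $D$ be the open
$\varepsilon$-ball around $v_0$, and let $\theta_0$ be given by
Lemma~\ref{l:conj}.

For $1\leq i\leq l$ choose a compact neighborhood $T_i\subset T$ of $v_i$ with
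$\ph^n(T_i)\subset\Int T_i$. We take these so small that the sets
$\theta_0(T_i)$ lie in disjoint closed disks in
$D\setminus\{\theta_0(v_0)\}$. Approximate $\ph$ within $\varepsilon$ by a
diffeomorphism $\ph'$, so closely that
\begin{itemize}
\item $(\theta_0)_*\ph'$ is still $\varepsilon$-close to $f$;
\item $\ph'^{\,n}(T_i)\subset T_i$, and each component of $T$ has a forward
$\ph'$-iterate in some $T_i$.
\end{itemize}
Since $v_0$ has period $n$, we can arrange in addition that $\ph'$ cyclically
permutes $2n$ tiny disks $\ph'^{\,k}(U)$ with disjoint closures near the orbit
of $v_0$, with $\ph'^{\,2n}=\id$ on them. They miss $Q$, and both $U$ and
$\ph'^{\,n}(U)$ are as close to $v_0$ as we wish.

Composing $\theta_0$ on the left with a diffeomorphism supported in $D$, we
obtain $\theta$ with
$$
\theta=\id\ \text{ on }U,\qquad \theta(T_i)\subset\ph'^{\,n}(U)\quad
(1\leq i\leq l).
$$
Moreover $\theta(Q)\subset A$. As $f$ is an isometry, $f'=\theta_*\ph'$ is
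$5\varepsilon$-close to $f$. So Lemma~\ref{l:open} gives a smooth lift with
boundary value
$$
W'=\eta\,\ph'f'^{-1}=\eta\,[\ph',\theta],
$$
where $\eta$ is $\delta$-close to the identity and supported in $Q$.

Put $x=\eta\ph'$ and $y=\theta$. Then $[x,y]=W'\,\theta_*(\eta^{-1})$, and the
last factor is supported in $A$. By Lemma~\ref{l:slide} with $j=1$, the
diffeomorphism $\kappa\,[x,y]$ is attained for some $\kappa$ with compact
support in $E$.

The conditions~\eqref{e:robust} hold for $x$, so $x^k(E)\cap E=\emptyset$ for
all $k\geq1$. On $T$ and on the orbit of $U$ we have $x=\ph'$. Hence each
component of $E$ has infinitely many iterates in some $T_i$, and
Lemma~\ref{l:absorb} applies. We conclude that a commutator $[x',y']$ is
attained, where $x'$ represents $\psi$ and $y'$ represents $\beta_0^{-1}$.

Finally put $a_0=y'x'y'^{-1}$ and $b_0=y'^{-1}$. These diffeomorphisms
represent $\alpha_0$ and $\beta_0$, and $[a_0,b_0]\,[x',y']=\id$. Together
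with the smooth lift which attains $[x',y']$, they lift the monodromy to
$\Diff_+\Sg$. This proves Theorem~\ref{th:per}.

\section{Further results}\label{s:final}

\subsection{Freely decomposable monodromy groups}
The two theorems also give a criterion which involves only the abstract
isomorphism type of the monodromy group.

\begin{corollary}
If $\rho(\pi_1B)$ is a free product of two non-trivial groups, then the bundle
is flat.
\end{corollary}
\begin{proof}
Join classifying spaces of the two factors by an interval, and represent
$\rho$ by a map from $B$ which is transverse to the midpoint. The preimage of
the midpoint is a union of disjoint circles with trivial monodromy. If all of
them bounded disks, the image of $\rho$ would be conjugate into one factor. So
one of them is essential, and Theorem~\ref{th:sum} or Theorem~\ref{th:per}
applies.
\end{proof}

Note that we do not assume that either free factor lifts to $\Diff_+\Sg$.

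\subsection{The remaining cases}
A non-flat surface bundle over a surface, if there is one, has non-trivial
monodromy along every essential simple closed curve. In particular it is
indecomposable under fiber sum, and it is not pulled back from another surface
except by a map homotopic to a covering. Indecomposable bundles exist in
abundance~\cite{BM}, so the question of~\cite{KM} is reduced by our results
but not answered.

In both proofs the freedom comes from regluing the bundle along a curve whose
monodromy preserves a lamination. An irreducible class of finite order
preserves no geodesic lamination at all. The following problem therefore marks
the limit of this approach.

\begin{problem}
Is there a homomorphism from the fundamental group of a closed surface of
genus at least two to $\Mg$ which sends every essential simple closed curve to
an irreducible class of finite order?
\end{problem}

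\end{document}
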